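\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title[Zero-dispersion limit for KP-II]{The zero-dispersion limit\\ for the KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the zero-dispersion limit of the KP-II equation in the plane, for every real
initial datum in $L^2(\R^2)$ and for all positive times, including those after wave breaking.
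The solutions converge weakly, and the limit is given by an explicit convex minimization problem
posed directly in terms of the datum. This is an analogue in two space dimensions of the theorem
of Lax and Levermore. We express the solution through a determinant of the initial-to-final map
of a heat operator, tested on exponentially-growing solutions. Each exponentially weighted
$L^2$-estimate for that operator bounds the determinant from above, and we prove that the best
of these bounds is asymptotically sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Long waves of small amplitude that travel mainly along the $x$-axis, in a medium whose dispersion
has size $\eps>0$, are modelled by the Kadomtsev--Petviashvili II (KP-II) equation
\begin{equation}\label{pb:KP}
\left\{
\begin{aligned}
&\partial_t u+6u\partial_x u+\eps^2\partial_x^3u+3\partial_x^{-1}\partial_y^2u=0
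&&\text{in }\R\times\R^2,\\
&u(0,\cdot)=u_0&&\text{in }\R^2.
\end{aligned}
\right.
\end{equation}
Data, solutions and test functions are real-valued, and $\D=C_c^\infty(\R^2)$. For $\eps\geq0$,
let $S^\eps(t)$ be the Fourier multiplier with symbol $e^{it(\eps^2\xi^3-3\eta^2/\xi)}$.
Bourgain \cite{B} (see also \cite{MST}) proved that \eqref{pb:KP} is globally well-posed in
$L^2(\R^2)$. We use the following parts of his theorem. The solution belongs to $C(\R;L^2)$, its
$L^2$-norm is constant, and $u_0\mapsto u(t)$ is continuous in $L^2$. If $u_0\in\D$, then
$u\in C(\R;H^k)$ for every $k$, and
\begin{equation}\label{id:Duhamel}
u(t)=S^\eps(t)u_0-6\int_0^tS^\eps(t-s)(u\partial_xu)(s)\,\dd s.
\end{equation}

The zero-dispersion problem asks whether the solution has a limit as $\eps\to0$, and what that
limit is. Solutions of the equation with $\eps=0$ may break in finite time. Beyond that time,
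computations show that the solutions of \eqref{pb:KP} develop rapid oscillations \cite{KSM}, so
one expects only a weak limit, and the dispersionless equation no longer identifies it. Lax and
Levermore \cite{LL} solved the corresponding problem for the Korteweg--de Vries equation. Here we
solve it for \eqref{pb:KP}.

Given $u\in L^2(\R^2)$, $t>0$ and $(x,y)\in\R^2$, set
\begin{equation}\label{id:notation}
c=\frac1{12t},\qquad V(X,Y)=u(X+cY^2,y+Y),\qquad \Pi(s)=\frac{2}{3\pi}s_+^{3/2},
\end{equation}
and define
\begin{equation}\label{id:N0}
\begin{aligned}
N^0_t[u](x,y)=\inf_{f\in\D}\int_{\R^2}\Big[&\Pi\big(c(X-x)+V+\partial_Yf+(\partial_Xf)^2\big)\\
&-\Pi\big(c(X-x)\big)-\Pi'\big(c(X-x)\big)V\Big]\,\dd X\,\dd Y.
\end{aligned}
\end{equation}
The integrand is locally integrable, and it is non-negative outside the support of $f$. Hence
the integral is well defined, possibly as $+\infty$.

\begin{main-theorem}\label{th:main}\sl
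Assume that $u_0^\eps\to u_0$ in $L^2(\R^2)$ as $\eps\to0$, and let $u^\eps$ be the solution of
\eqref{pb:KP} with datum $u_0^\eps$. Then, for every $t>0$, the function $N^0_t[u_0]$ is locally
integrable and
\[
u^\eps(t)\rightharpoonup S^0(t)u_0+2\,\partial_x^2N^0_t[u_0]\qquad\text{weakly in }L^2(\R^2).
\]
When tested against a fixed element of $L^2(\R^2)$, the convergence is uniform for $t$ in
bounded sets.
\end{main-theorem}

Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$. The theorem concerns the weak
limit only. It gives no rate, and it does not describe the shape of the oscillations.

The Lax operator of \eqref{pb:KP} is the heat operator $\eps\partial_y-\eps^2\partial_x^2-u$, in
which $y$ plays the role of time. We treat it with an idea taken from the work of Alberola,
Aroua and Caro \cite{AAC} on an inverse problem. They read the initial-to-final map of a heat
operator by pairing exponentially-growing solutions of the forward and backward equations. They
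control these solutions with an exponentially weighted $L^2$-estimate, which comes from the
moment generating function of a Gaussian variable. In our setting the same pairings form a
kernel, and the Fredholm determinant of this kernel yields the solution of \eqref{pb:KP}.

A toy model explains how weighted estimates lead to \eqref{id:N0}. Let $\psi$ solve
$\eps\partial_Y\psi=(\eps^2\partial_X^2+U)\psi$ in a bounded interval, with Dirichlet conditions.
For a smooth function $f$, the product $\tilde\psi=e^{f/\eps}\psi$ satisfies
\[
\frac\eps2\frac{\dd}{\dd Y}\|\tilde\psi\|_{L^2}^2
=\big\langle\big(\eps^2\partial_X^2+U+\partial_Yf+(\partial_Xf)^2\big)\tilde\psi,\tilde\psi\big\rangle .
\]
The weights of \cite{AAC} correspond to $f=\lambda X-\lambda^2Y$, for which the two new terms
cancel. The growth of one solution is limited by the top eigenvalue of the operator on the right.
The growth of the volume spanned by several solutions is limited by the sum of its positive
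eigenvalues, and by Weyl's law this sum is close to
$\eps^{-1}\int\Pi(U+\partial_Yf+(\partial_Xf)^2)\,\dd X$. Thus every weight gives an upper bound
for a determinant. The main point is to show that nothing is lost after optimizing in $f$. We get
lower bounds from the positivity of the heat flow on antisymmetric functions, and then prove
that the two families of bounds meet.

Positivity has a second consequence. The nonlinear part of the solution is $\partial_x^2$ of a
non-negative \emph{convex} function of the datum. This gives a stability estimate that is uniform
in $\eps$, see \eqref{in:Lipschitz}, and it is the reason why all of $L^2$ can be reached.

In one space dimension, zero-dispersion limits have a long history. The theory of Lax and
Levermore \cite{LL} was extended to further data by Venakides \cite{V}, and refined by Deift,
Venakides and Zhou \cite{DVZ}. Jin, Levermore and McLaughlin \cite{JLM} treated the defocusing
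Schr\"odinger hierarchy. For the Benjamin--Ono equation, Miller and Xu \cite{MX} found the limit
for a class of positive data, and G\'erard \cite{Ge} did so for data in $L^2\cap L^\infty$ by
means of an explicit formula. For the KP equations, Manakov and Santini \cite{MS} analysed the
breaking of dispersionless solutions. Klein, Sparber and Markowich \cite{KSM} studied the
oscillatory regime numerically, Dubrovin, Grava and Klein \cite{DGK} conjectured a description
of its onset, and Ablowitz, Biondini and Wang \cite{ABW} derived modulation equations formally.

At fixed $\eps$, the inverse scattering method for KP-II is due to Ablowitz, Bar Yaacov and Fokas
\cite{ABF}. Grinevich \cite{Gr} showed that the direct transform is non-singular for large real
potentials with exponential decay, and Chen \cite{C} has proved scattering for large localized
data. Determinantal solutions go back to Zakharov and Shabat \cite{ZS} and to P\"oppe and
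Sattinger \cite{PS}. Quastel and Remenik \cite{QRe} connected them with random growth. The closest
work to our Sections~\ref{sec:CGO} and~\ref{sec:det} is that of Quastel and Rodriguez \cite{QRo},
who give an Airy path integral representation for KP-II. It prompted our use of the Airy operator,
and we claim no novelty for the existence of such a representation at fixed $\eps$. We prove the
version that we need, including its identification with Bourgain's solution.

Several other ingredients have known sources. The positivity of the antisymmetric heat flow is due
to Karlin and McGregor \cite{KM}, and the Fermi sea of the Airy operator was used by Pr\"ahofer
and Spohn \cite{PrS}. The action in Section~\ref{sec:duality} is the one found by Matytsin
\cite{Ma}, and justified by Guionnet and Zeitouni \cite{GZ}, for Dyson's Brownian motion. Our
lower bound combines the method of Donsker and Varadhan \cite{DV} with a change of variables in
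the orbitals, as in Harriman \cite{Ha}.

To our knowledge, no earlier result gives the existence of the zero-dispersion limit of KP-II
beyond the breaking time for a general class of data on $\R^2$. Theorem~\ref{th:main} also needs
none of the assumptions on sign or shape made in \cite{LL,V}, because its proof involves no WKB
analysis of scattering data.

\subsection*{Contents}
Section~\ref{sec:CGO} builds the determinant from exponentially-growing solutions.
Section~\ref{sec:det} relates it to an initial-to-final map and to the solution of
\eqref{pb:KP}. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}, using two results
whose proofs are postponed. These are the key inequalities, proved in Section~\ref{sec:key}, and
the absence of a duality gap, proved in Section~\ref{sec:duality}. Appendix~\ref{app:spectral}
contains a lemma on spectral kernels.

\section{Exponentially-growing solutions}\label{sec:CGO}
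In this section $\eps=1$, $t>0$ and $c=1/(12t)$.

\subsection{The leading term}
We superpose the solutions $e^{kx+k^2y}$ of the heat equation along a contour $\Gamma$ that goes
from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$:
\begin{equation}\label{id:A}
A_t(x,y)=\frac1{2\pi i}\int_\Gamma e^{kx+k^2y+4tk^3}\,\dd k
=c^{1/3}e^{-cxy+\frac23c^2y^3}\Ai\big(c^{1/3}(cy^2-x)\big).
\end{equation}
The second expression follows from the shift $k\mapsto k-cy$. We have
$\partial_yA_t=\partial_x^2A_t$ and $\partial_tA_t=4\partial_x^3A_t$. Fix $y_0\in\R$ and put
\[
\psi_b^\sharp(x,y)=A_t(x-b,y-y_0),\qquad \chi_b(x,y)=A_t(x-b,y_0-y).
\]
These functions solve the forward and the backward heat equation, respectively. As
$b\to+\infty$, they and their derivatives decay faster than any exponential, locally uniformly
in the other variables.

We also write $\phi_b(X)=c^{1/3}\Ai(c^{1/3}(b-X))$. A classical identity
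\cite[Lemma 2.6]{O} states that
\begin{equation}\label{id:Airy}
\begin{aligned}
H_\beta(X,X')&:=\int_\R e^{\beta cb}\phi_b(X)\phi_b(X')\,\dd b\\
&=\frac1{\sqrt{4\pi\beta}}\exp\Big(-\frac{(X-X')^2}{4\beta}+\frac{c\beta(X+X')}2+\frac{c^2\beta^3}{12}\Big)
\end{aligned}
\end{equation}
for $\beta>0$, and hence for $\operatorname{Re}\beta>0$.

\subsection{The correction term and the determinant}
Given $u\in\D$, let $\psi_b^\flat$ be the solution of
$(\partial_y-\partial_x^2-u)\psi_b^\flat=u\psi_b^\sharp$ that is a Schwartz function of $x$ and
vanishes for $y$ near $-\infty$. It is given by a Volterra series. Then
$\psi_b=\psi_b^\sharp+\psi_b^\flat$ solves $(\partial_y-\partial_x^2-u)\psi_b=0$. We define
\[
M(a,b)=\int_{\R^2}\chi_a\,u\,\psi_b,\qquad
\tau_t[u](x_0,y_0)=\sum_{n\geq0}\frac1{n!}\int_{(x_0,\infty)^n}\det[M(b_i,b_j)]_{i,j\leq n}\,\dd b.
\]
Suppose that $u$ depends smoothly on parameters and keeps its support in a fixed compact set.
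Then $M$ is smooth in $t$, $y_0$ and these parameters, and all its derivatives decay faster than
any exponential as $a$ or $b$ tends to $+\infty$. By Hadamard's inequality, the series converges
and can be differentiated term by term. We denote the derivative with respect to $u$ by $D$. At
$u=0$, this derivative is the linear map
\[
\ell_t[u](x_0,y_0)=\int_{x_0}^\infty\int_{\R^2}\chi_b\,u\,\psi_b^\sharp\ \dd b.
\]

\begin{lemma}\label{lem:linear}\sl
For $u\in\D$, we have $2\partial_x^2\ell_t[u]=S^1(t)u$.
\end{lemma}

\begin{proof}
By \eqref{id:A}, $\partial_x\ell_t[u]=-\mathcal K*u$, where
$\mathcal K(x,y)=\phi_x(-cy^2)^2$. Let $a=\sigma-i\xi$ with $\sigma>0$. Formula \eqref{id:Airy}
with $\beta=a/c$ shows that $e^{\sigma x}\mathcal K$ is integrable and that
\[
\int_{\R^2}e^{ax-i\eta y}\mathcal K
=\Big(\frac{c}{4\pi a}\Big)^{1/2}e^{ta^3}\int_\R e^{-acy^2-i\eta y}\,\dd y
=\frac1{2a}e^{t(a^3-3\eta^2/a)}.
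\]
Hence $2e^{\sigma x}\partial_x^2\ell_t[u]$ is obtained from $e^{\sigma x}u$ by the Fourier
multiplier $e^{t(a^3-3\eta^2/a)}$. This multiplier is bounded by $e^{t\sigma^3}$, and it tends
almost everywhere to the symbol of $S^1(t)$ as $\sigma\to0$.
\end{proof}

For $q\in\D$ and $u=\partial_xq$, the KP-II vector field is
\[
F(q)=-\partial_x^3u-6u\partial_xu-3\partial_y^2q\in\D.
\]

\begin{proposition}\label{prop:Lax}\sl
Consider $q\in\D$ and $u=\partial_xq$. Then
\[
\partial_t\tau_t[u]=D\tau_t[u]\big(F(q)\big),\qquad
\partial_t\ell_t[u]=\ell_t\big[F(q)+6u\partial_xu\big].
\]
\end{proposition}

\begin{proof}
Let $B=-4\partial_x^3+B'$, where $B'=-6u\partial_x-3(\partial_xu)-3(\partial_yq)$ has compactly
supported coefficients. A direct computation gives the Lax identity \cite{ZS}
\[
[\partial_y-\partial_x^2-u,B]=F(q).
\]
Let a dot denote the derivative at $h=0$ along the path $(u+hF(q),t-h)$. Then
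$\dot\psi_b^\sharp=-4\partial_x^3\psi_b^\sharp$, $\dot\chi_a=-4\partial_x^3\chi_a$ and
$(\partial_y-\partial_x^2-u)\dot\psi_b=F(q)\psi_b$. Therefore
\[
\dot\psi_b-B\psi_b=\dot\psi_b^\flat-B\psi_b^\flat-B'\psi_b^\sharp
\]
is annihilated by $\partial_y-\partial_x^2-u$. It is a Schwartz function of $x$ and vanishes for
$y$ near $-\infty$, so it is zero. Since $u\psi_b=(\partial_y-\partial_x^2)\psi_b$, we get
\[
(u\psi_b)^{\textstyle\cdot}=(\partial_y-\partial_x^2)B\psi_b
=-4\partial_x^3(u\psi_b)+(\partial_y-\partial_x^2)B'\psi_b.
\]
It follows that
\[
\dot M(a,b)=\int_{\R^2}\Big[-4(\partial_x^3\chi_a)u\psi_b-4\chi_a\partial_x^3(u\psi_b)
+\chi_a(\partial_y-\partial_x^2)B'\psi_b\Big].
\]
Every term has compact support. After integrating by parts, the first two cancel and the third
vanishes. Thus $\dot\tau=0$, which is the first identity. To obtain the second one, replace $q$
by $hq$ in the first and differentiate at $h=0$.
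\end{proof}

For general $\eps>0$, we define
\[
\tau^\eps_t[u](x,y)=\tau_{t/\eps}[u(\eps\,\cdot)](x/\eps,y/\eps),\qquad
\ell^\eps_t[u](x,y)=\ell_{t/\eps}[u(\eps\,\cdot)](x/\eps,y/\eps).
\]
The same dilation of $(t,x,y)$ reduces \eqref{pb:KP} to the case $\eps=1$.

\section{Initial-to-final determinant formula}\label{sec:det}
\subsection{Approximation in a box}
Fix $u\in\D$, $t>0$ and $(x,y)\in\R^2$. Let $c$ and $V$ be as in \eqref{id:notation}, and set
$\mu=cx$. Take $R$ and $T$ so large that $V$ is supported in $\Sigma=(-R,R)\times(-T,T)$. Let
\[
L_R=\eps^2\partial_X^2+cX
\]
act in $L^2(-R,R)$ with Dirichlet conditions. Denote its eigenvalues by $E_1>E_2>\cdots$ and its
real orthonormal eigenfunctions by $\varphi_i$. Let $m$ be the number of eigenvalues larger than
$\mu$. Consider the initial-to-final map $\mathcal U:\psi(\cdot,-T)\mapsto\psi(\cdot,T)$ of
\begin{equation}\label{eq:box}
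\eps\partial_Y\psi=(L_R+V)\psi,
\end{equation}
and define
\begin{gather*}
\tau_R=e^{-2T(E_1+\dots+E_m)/\eps}\det[\langle\varphi_i,\mathcal U\varphi_j\rangle]_{i,j\leq m},\\
\varrho=\sum_{i\leq m}\varphi_i^2,\qquad \kappa=\sum_{i\leq m}(cX-E_i)\varphi_i^2,\qquad
\ell_R=\frac1\eps\int_\Sigma V\varrho.
\end{gather*}
The number $\tau_R$ does not depend on $T$, and it equals $1$ if $m=0$.

\begin{proposition}\label{prop:box}\sl
As $R\to\infty$, we have $\tau_R\to\tau^\eps_t[u](x,y)$ and $\ell_R\to\ell_t^\eps[u](x,y)$.
\end{proposition}

\begin{proof}
By dilation we may take $\eps=1$. Fix a compact rectangle $Z$ that contains the support of $V$.
Let $\mathcal G_R$ be the operator on bounded functions on $Z$ with kernel
$\one_{Y>Y'}e^{(Y-Y')L_R}(X,X')$, and set $\mathcal T_R=V\sum_{n\geq0}(\mathcal G_RV)^n$.

Let $\psi_j$ solve \eqref{eq:box} and equal $e^{E_jY}\varphi_j$ at $Y=-T$. By Duhamel's formula,
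$V\psi_j=\mathcal T_R[e^{E_jY}\varphi_j]$. Integrating the derivative of
$\langle e^{-E_iY}\varphi_i,\psi_j\rangle$, we obtain the analogue of
\cite[Proposition 2.1]{AAC}:
\[
e^{-(E_i+E_j)T}\langle\varphi_i,\mathcal U\varphi_j\rangle
=\delta_{ij}+\int_Ze^{-E_iY}\varphi_i\,\mathcal T_R[e^{E_jY}\varphi_j].
\]

The kernel $M$, with $y_0=y$, has the same structure. At the point $(X+cY^2,y+Y)$, and with
$\theta=-cXY-c^2Y^3/3$, formula \eqref{id:A} gives
\[
\psi_b^\sharp=e^{\theta}e^{cbY}\phi_b(X),\qquad \chi_a=e^{-\theta}e^{-caY}\phi_a(X).
\]
In these coordinates, the usual heat kernel multiplied by $e^{-\theta(X,Y)+\theta(X',Y')}$ equals
$H_{Y-Y'}(X,X')$, as one sees by expanding the square. Define $\mathcal G$ and $\mathcal T$ as
above, with $H_{Y-Y'}$ in place of $e^{(Y-Y')L_R}$. Then
\[
M(a,b)=\int_Ze^{-caY}\phi_a\,\mathcal T[e^{cbY}\phi_b].
\]

Introduce the following kernels on $Z\times Z$:
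\[
K_R=\sum_{i\leq m}e^{E_i(Y-Y')}\varphi_i(X)\varphi_i(X'),\qquad
K=\int_x^\infty e^{cb(Y-Y')}\phi_b(X)\phi_b(X')\,\dd b.
\]
The terms of a Fredholm series are universal polynomials in the traces of the iterated kernels.
By Fubini's theorem, $\tau_R$ and $\tau_t[u](x,y)$ are therefore the Fredholm determinants on $Z$
of the kernels $\mathcal T_RK_R$ and $\mathcal TK$.

By Lemma~\ref{lem:spectral}(i)--(ii), $K_R\to K$ pointwise and boundedly. Formula \eqref{id:FK}
shows that $\mathcal G_R\to\mathcal G$ in operator norm, and that
$\|(\mathcal G_RV)^n\|\leq C^n/n!$ uniformly in $R$. Thus $\mathcal T_RK_R\to\mathcal TK$
pointwise and boundedly, and the determinants converge by Hadamard's inequality and dominated
convergence. Finally, $\ell_R$ and $\ell_t[u](x,y)$ are the integrals of $V$ against the
diagonals of $K_R$ and $K$.
\end{proof}

We call $d\in\D$ a \emph{displacement} if $\partial_Xd>-1$ everywhere. From now on, subscripts
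$X$ and $Y$ denote derivatives. The next proposition contains the key inequalities, and it is
proved in Section~\ref{sec:key}.

\begin{proposition}\label{prop:key}\sl
The number $\tau_R$ is positive, and $\log\tau_R$ is a convex function of $V$. For every
$f\in\D$,
\begin{equation}\label{in:upper}
\eps\log\tau_R\leq\int_\R\big[\tr(L_R-\mu+V+f_Y+f_X^2)_+-\tr(L_R-\mu)_+\big]\,\dd Y.
\end{equation}
For every displacement $d$ supported in $\{|X|<R\}$,
\begin{equation}\label{in:lower}
\eps\log\tau_R\geq\int_{\R^2}\Big[\Big(V(X+d,Y)+cd-\frac{d_Y^2}4+\eps^2r\Big)\varrho
-\big((1+d_X)^{-2}-1\big)\kappa\Big],
\end{equation}
where $r\in\D$ depends only on $d$, and $r=0$ if $d=0$.
\end{proposition}

Taking $d=0$ gives $\log\tau_R\geq\ell_R$. By Proposition~\ref{prop:box}, $\tau_t^\eps[u]$ is
positive, and
\[
N_t^\eps[u]=\eps^2\big(\log\tau_t^\eps[u]-\ell_t^\eps[u]\big)
\]
is, at each point $(x,y)$, a non-negative convex function of $u\in\D$.

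\subsection{A stability estimate uniform in the dispersion}
\begin{proposition}\label{prop:bound}\sl
There is an absolute constant $C$ such that, for all $\eps,t>0$, $u,v\in\D$, $y\in\R$ and every
bounded interval $I$,
\begin{gather}
\int_IN_t^\eps[u](x,y)\,\dd x\leq C(t|I|)^{1/2}\|u\|_{L^2}^2,\label{in:size}\\
\int_I\big|N_t^\eps[u]-N_t^\eps[v]\big|(x,y)\,\dd x
\leq C(t|I|)^{1/2}\big(\|u\|_{L^2}+\|v\|_{L^2}\big)\|u-v\|_{L^2}.\label{in:Lipschitz}
\end{gather}
Both inequalities also hold for $\eps=0$ and $u,v\in L^2(\R^2)$.
\end{proposition}

\begin{proof}
For fixed $Y$, let $(\tilde E_i,\tilde\varphi_i)$ be the eigenpairs of $L_R+V(\cdot,Y)$. Let $P$
and $\tilde P$ be the spectral projections of $L_R$ and $L_R+V$ on $(\mu,\infty)$. By the
variational principle, $\tr(L_R+V-\mu)_+\leq\tr(L_R-\mu)_++\tr(\tilde PV)$. So \eqref{in:upper}
with $f=0$ gives
\begin{equation}\label{in:projections}
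0\leq\eps(\log\tau_R-\ell_R)\leq\int_\R\tr\big((\tilde P-P)V\big)\,\dd Y.
\end{equation}

Inequality \eqref{in:size} is invariant under the dilation, so we take $\eps=1$. Let $x_I$ be the
centre of $I$, and put $\Theta(E)=|\{x\in I:cx<E\}|$. This function is $c^{-1}$-Lipschitz, takes
values in $[0,|I|]$, and is constant on each side of $cI$. Hence, for $E'\neq E$,
\[
0\leq\frac{\Theta(E')-\Theta(E)}{E'-E}\leq G(E):=\frac{4|I|}{c|I|+|E-cx_I|}.
\]
Note that $V$ does not depend on $x$, and that
$(\tilde E_i-E_j)\langle\tilde\varphi_i,\varphi_j\rangle=\langle\tilde\varphi_i,V\varphi_j\rangle$.
Therefore
\begin{align*}
\int_I\tr\big((\tilde P-P)V\big)\,\dd x
&=\sum_{i,j}\big(\Theta(\tilde E_i)-\Theta(E_j)\big)
\langle\tilde\varphi_i,\varphi_j\rangle\langle\tilde\varphi_i,V\varphi_j\rangle\\
&\leq\sum_{i,j}G(E_j)\langle\tilde\varphi_i,V\varphi_j\rangle^2
=\int V^2\,G(L_R)(X,X)\,\dd X.
\end{align*}
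The first double sum converges absolutely, because $\Theta$ vanishes on all but finitely many
eigenvalues. By Lemma~\ref{lem:spectral}(i)--(ii), $G(L_R)(X,X)$ converges boundedly on the
support of $V$ as $R\to\infty$. Since $\Ai(s)^2\leq C|s|^{-1/2}$, its limit satisfies
\[
\int_\R G(cb)\phi_b(X)^2\,\dd b
\leq\frac{C|I|}{c^{1/2}}\int_\R\frac{\dd b}{(|I|+|b-x_I|)\,|b-X|^{1/2}}\leq C(t|I|)^{1/2}.
\]
Fatou's lemma and the identity $\|V\|_{L^2}=\|u\|_{L^2}$ now give \eqref{in:size}.

Consider next $\eps=0$. The integrand in \eqref{id:N0} is at least $\Pi'(c(X-x))f_Y$, whose
integral is zero. It is also jointly convex in $(V,f)$, because $\Pi$ is convex and
non-decreasing. So $N_t^0$ is non-negative and convex in $u$. It is measurable in $(x,y)$, since
the infimum can be taken over a fixed countable set of functions. To get \eqref{in:size}, take
$f=0$, use
\[
\Pi(s+V)-\Pi(s)-\Pi'(s)V\leq V^2|s|^{-1/2}
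\]
with $s=c(X-x)$, and integrate first in $x$.

Finally, let $\eps\geq0$ and $u\neq v$. Set
$\vartheta=\|u-v\|_{L^2}/(\|u\|_{L^2}+\|v\|_{L^2})\in(0,1]$ and $z=u+(v-u)/\vartheta$. Then
$v=(1-\vartheta)u+\vartheta z$ and $\|z\|_{L^2}\leq2(\|u\|_{L^2}+\|v\|_{L^2})$. Convexity and
non-negativity give $N_t^\eps[v]\leq N_t^\eps[u]+\vartheta N_t^\eps[z]$. Applying
\eqref{in:size} to $z$, and then exchanging $u$ and $v$, we obtain \eqref{in:Lipschitz}.
\end{proof}

For $\eps>0$, inequality \eqref{in:Lipschitz} extends $N_t^\eps$ to a map from $L^2(\R^2)$ to
$L^1_{\rm loc}(\R^2)$. These maps are Lipschitz on bounded sets, uniformly in $\eps\geq0$.

\begin{corollary}\label{cor:formula}\sl
For $\eps,t>0$ and $u_0\in L^2(\R^2)$, the solution of \eqref{pb:KP} is
\[
u(t)=S^\eps(t)u_0+2\partial_x^2N_t^\eps[u_0].
\]
\end{corollary}

\begin{proof}
We take $\eps=1$ and drop it from the notation. Both sides, as distributions, depend continuously
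on $u_0\in L^2$. Since $\partial_x\D$ is dense in $L^2$, we may assume that $u_0=\partial_xq_0$
with $q_0\in\D$. By \eqref{id:Duhamel}, $u=\partial_xq$ with
\[
q(s)=S(s)q_0-3\int_0^sS(s-s')u(s')^2\,\dd s'.
\]
Thus $q\in C(\R;H^k)$ for all $k$, and $\partial_su=F(q)$.

Mollify $q$ in time and then cut it off in space. A diagonal choice of the two parameters gives
smooth functions $q_n$, compactly supported in space, such that $q_n\to q$ in $C([0,t];H^5)$ and
such that, with $v_n=\partial_xq_n$,
\[
r_n:=\partial_sv_n-F(q_n)\to0\quad\text{in }C([0,t];L^2).
\]
By Proposition~\ref{prop:Lax}, for $0\leq s<t$,
\[
\frac{\dd}{\dd s}N_{t-s}[v_n(s)]=\ell_{t-s}[6v_n\partial_xv_n]+DN_{t-s}[v_n](r_n).
\]
Pair this identity with $2\partial_x^2\zeta$, where $\zeta\in\D$, and integrate in $s$. By
\eqref{in:size}, $N_{t-s}[v_n(s)]\to0$ in $L^1_{\rm loc}$ as $s\to t$. By \eqref{in:Lipschitz},
the pairing of the last term is $O(\|r_n(s)\|_{L^2})$, uniformly in $n$ and $s$. Using
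Lemma~\ref{lem:linear}, we find
\[
\langle2\partial_x^2N_t[v_n(0)],\zeta\rangle
=-6\int_0^t\langle S(t-s)(v_n\partial_xv_n),\zeta\rangle\,\dd s+o(1).
\]
It remains to let $n\to\infty$ and compare with \eqref{id:Duhamel}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}
We first show that
\begin{equation}\label{id:pointwise}
\lim_{\eps\to0}N_t^\eps[u](x,y)=N_t^0[u](x,y)\qquad\text{for }u\in\D.
\end{equation}
After a translation we may assume that $x=0$, so that $\mu=0$. Write
\[
\rho_0(X)=\Pi'(cX)=\frac1\pi(cX)_+^{1/2},\qquad p(X)=\Pi(cX),\qquad g(s)=(1+s)^{-2}-1+2s.
\]
The function $g$ is convex and non-negative on $(-1,\infty)$, and $g(0)=0$. Moreover,
\begin{equation}\label{id:p}
p'=c\rho_0,\qquad cX\rho_0=\tfrac32p,\qquad \tfrac{\pi^2}3\rho_0^3=\tfrac12p.
\end{equation}
For $f\in\D$ and a displacement $d$, define
\begin{align*}
\mathcal J(f)&=\int_{\R^2}\big[\Pi(cX+V+f_Y+f_X^2)-p\big],\\
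\mathcal I(d)&=\int_{\{X>0\}}\Big[V(X+d,Y)\rho_0-\frac14d_Y^2\rho_0-\frac12p\,g(d_X)\Big].
\end{align*}
Thus $N_t^0[u](0,y)=\inf\mathcal J-\int V\rho_0$. We shall use the following result, whose proof
is given in Section~\ref{sec:duality}.

\begin{proposition}\label{prop:duality}\sl
For every $V\in\D$, we have $\sup_d\mathcal I(d)\geq\inf_f\mathcal J(f)$.
\end{proposition}

By Proposition~\ref{prop:box}, we can choose $R=R(\eps)\geq1/\eps$ so that
\[
\big|N_t^\eps[u](0,y)-\eps^2(\log\tau_R-\ell_R)\big|\leq\eps^2.
\]
Apply Lemma~\ref{lem:spectral}(i) and (iii) with $G=\one_{(0,\infty)}$ and with $G(E)=E_+$. This
gives
\[
\eps\varrho\to\rho_0,\qquad \eps\kappa\to cX\rho_0-p=\tfrac12p,
\]
pointwise and locally boundedly. In particular, $\eps^2\ell_R\to\int V\rho_0$. Multiply
\eqref{in:lower} by $\eps$ and use $\int cd\rho_0=-\int p\,d_X$. We obtain
\[
\liminf_{\eps\to0}\eps^2\log\tau_R\geq\mathcal I(d)
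\]
for every displacement $d$.

Now take $f\in\D$ and put $w=V+f_Y+f_X^2\in\D$. The first-order perturbation formula for simple
eigenvalues gives, for each $Y$,
\[
\tr(L_R+w)_+-\tr(L_R)_+=\int_0^1\!\!\int w\,\one_{(0,\infty)}(L_R+sw)(X,X)\,\dd X\,\dd s.
\]
By \eqref{in:upper}, Lemma~\ref{lem:spectral} and dominated convergence,
\[
\limsup_{\eps\to0}\eps^2\log\tau_R\leq\int_0^1\!\!\int_{\R^2}w\,\Pi'(cX+sw)\ \dd s=\mathcal J(f).
\]
Proposition~\ref{prop:duality} now implies that $\eps^2\log\tau_R\to\inf\mathcal J$, and
\eqref{id:pointwise} follows.

For $u\in\D$, inequality \eqref{in:projections} and Lemma~\ref{lem:spectral}(i) show that
$N_t^\eps[u]$ is locally bounded in $(x,y)$, uniformly for $\eps\leq1$. Hence
\eqref{id:pointwise} also holds in $L^1_{\rm loc}(\R^2)$. Since $\D$ is dense in $L^2$ and
\eqref{in:Lipschitz} is uniform in $\eps\geq0$, we conclude that
\[
N_t^\eps[u_0^\eps]\to N_t^0[u_0]\quad\text{in }L^1_{\rm loc}(\R^2)
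\]
whenever $u_0^\eps\to u_0$ in $L^2$. We also have $S^\eps(t)u_0^\eps\to S^0(t)u_0$ in $L^2$. By
Corollary~\ref{cor:formula}, $u^\eps(t)$ converges to the stated limit in the sense of
distributions. The convergence is weak in $L^2$ because
$\|u^\eps(t)\|_{L^2}=\|u_0^\eps\|_{L^2}$ is bounded.

Finally, for $\zeta\in\D$ the equation gives
\[
\frac{\dd}{\dd t}\langle u^\eps,\partial_x\zeta\rangle
=3\langle(u^\eps)^2,\partial_x^2\zeta\rangle
+\langle u^\eps,\eps^2\partial_x^4\zeta+3\partial_y^2\zeta\rangle.
\]
The right-hand side is bounded uniformly in $t$ and in small $\eps$. So these pairings are
equicontinuous in $t$, and they converge uniformly on bounded sets. The density of
$\partial_x\D$ in $L^2$ finishes the proof. \qed

\section{Weighted estimates for the determinant}\label{sec:key}
This section proves Proposition~\ref{prop:key}. The case $m=0$ is trivial, so we assume that
$m\geq1$. We enlarge $T$ so that $f$ and $d$ are supported in $\{|Y|<T\}$.

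\subsection{Positivity and convexity}
Let $\psi_i$ solve \eqref{eq:box} with $\psi_i(\cdot,-T)=\varphi_i$. In the chamber
$W=\{-R<X_1<\dots<X_m<R\}$, consider
\[
\Omega=\det[\varphi_i(X_j)],\qquad \Psi(Y)=\det[\psi_i(X_j,Y)],\qquad
U=\sum_{j\leq m}\big(cX_j+V(X_j,Y)\big).
\]
The functions $\Omega$ and $\Psi$ are smooth in $\overline W$ and vanish on $\partial W$. We have
$\Psi(-T)=\Omega$ and $\eps\partial_Y\Psi=(\eps^2\Delta+U)\Psi$. Expanding the determinants gives
$\int_W\Omega^2=1$ and
\begin{equation}\label{id:overlap}
\eps\log\tau_R=\eps\log\int_W\Omega\,\Psi(T)-2T\sum_{i\leq m}E_i,
\end{equation}
once we know that the integral is positive.

Odd reflection identifies $H_0^1(W)$ with the antisymmetric elements of $H_0^1((-R,R)^m)$. Hence
$\Omega$ is the principal Dirichlet eigenfunction of $\eps^2\Delta+c\sum_jX_j$ in the connected
set $W$. Changing the sign of $\varphi_1$ if necessary, we have $\Omega>0$ in $W$. The maximum
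principle then gives $C^{-1}\Omega\leq\Psi\leq C\Omega$, where $C$ depends on all the parameters.
In particular, $\tau_R>0$. By the Feynman--Kac formula in $W$,
\[
\tau_R=\int\exp\Big(\frac1\eps\sum_{j\leq m}\int_{-T}^TV(\omega_j(Y),Y)\,\dd Y\Big)\,\dd\mathbb P(\omega),
\]
where $\mathbb P$ is a positive measure on paths that does not depend on $V$. H\"older's
inequality shows that $\log\tau_R$ is convex.

\subsection{The upper bound}
Set $\tilde\Psi=\exp(\eps^{-1}\sum_jf(X_j,Y))\Psi$ and $w=V+f_Y+f_X^2$. We have
\[
e^{f/\eps}\,\eps^2\partial_X^2\,e^{-f/\eps}=\eps^2\partial_X^2+f_X^2-\eps(2f_X\partial_X+f_{XX}),
\]
and the last term is skew-symmetric. Writing $(L_R+w)_j$ for the operator that acts in the
variable $X_j$, we get
\begin{align*}
\frac\eps2\frac{\dd}{\dd Y}\|\tilde\Psi\|_{L^2(W)}^2
&=\sum_{j\leq m}\langle(L_R+w)_j\tilde\Psi,\tilde\Psi\rangle\\
&\leq\big(m\mu+\tr(L_R+w-\mu)_+\big)\|\tilde\Psi\|_{L^2(W)}^2.
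\end{align*}
Indeed, on antisymmetric functions the quadratic form is bounded by the sum of the $m$ largest
eigenvalues of $L_R+w$. At $Y=\pm T$ we have $\tilde\Psi=\Psi$. Moreover,
$\sum_{i\leq m}E_i=m\mu+\tr(L_R-\mu)_+$. So \eqref{in:upper} follows from \eqref{id:overlap} and
the inequalities of Gr\"onwall and Cauchy--Schwarz.

\subsection{The lower bound}
For each $Y$, the map $\gamma=X+d(X,Y)$ is an increasing diffeomorphism of $[-R,R]$. Define
orthonormal functions $\varphi_i^d(\cdot,Y)$ and a velocity $v$ by
\[
\varphi^d_i(\gamma,Y)=\gamma_X^{-1/2}\varphi_i(X),\qquad v(\gamma,Y)=d_Y(X,Y).
\]
Set $\Phi=\det[\varphi^d_i(X_j,Y)]$ and $\mathbf v=(v(X_j,Y))_{j\leq m}$. Then $\Phi$ vanishes
on $\partial W$ and $\Phi(\pm T)=\Omega$. The density $\Phi^2$ is the push-forward of $\Omega^2$
when $\gamma$ acts on each coordinate. Hence $\partial_Y\Phi^2+\diver(\Phi^2\mathbf v)=0$.

Let $\delta>0$ and $\mathbf g=\eps\Phi\nabla\log(\Psi+\delta)$. Integrating by parts and
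completing the square,
\begin{align*}
\eps\frac{\dd}{\dd Y}\int_W\Phi^2\log(\Psi+\delta)
&=\int_W\Big[|\mathbf g|^2+\mathbf g\cdot(\Phi\mathbf v-2\eps\nabla\Phi)+\frac{\Psi}{\Psi+\delta}U\Phi^2\Big]\\
&\geq\int_W\Big[\frac{\Psi}{\Psi+\delta}U\Phi^2-\Big|\frac12\Phi\mathbf v-\eps\nabla\Phi\Big|^2\Big].
\end{align*}
The cross term in the last square has zero integral in $Y$, because
\[
\int_W\Phi\,\mathbf v\cdot\nabla\Phi=-\frac12\int_W\Phi^2\diver\mathbf v
=-\frac12\frac{\dd}{\dd Y}\int\varrho\log\gamma_X\,\dd X.
\]
Integrate in $Y$ and let $\delta\to0$, which is allowed since $\Psi$ and $\Omega$ are comparable.
With Jensen's inequality, we obtain
\begin{align*}
\eps\log\int_W\Omega\,\Psi(T)&\geq\eps\int_W\Omega^2\log\frac{\Psi(T)}\Omega\\
&\geq\int_{-T}^T\int_W\Big[\Big(U-\frac{|\mathbf v|^2}4\Big)\Phi^2-\eps^2|\nabla\Phi|^2\Big].
\end{align*}
By orthonormality and a change of variables, the last expression equals
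\[
\int_\Sigma\Big[\Big(c\gamma+V(\gamma,Y)-\frac{d_Y^2}4\Big)\varrho
-\frac{\eps^2}{\gamma_X^2}\sum_{i\leq m}\Big(\varphi_i'-\frac{\gamma_{XX}}{2\gamma_X}\varphi_i\Big)^2\Big].
\]
According to \eqref{id:overlap}, we must subtract
\[
2T\sum_{i\leq m}E_i=\int_\Sigma\Big[cX\varrho-\eps^2\sum_{i\leq m}(\varphi_i')^2\Big].
\]
The eigenvalue equation gives $\eps^2\sum_i(\varphi_i')^2=\kappa+\eps^2\varrho''/2$, and we have
$\sum_i\varphi_i\varphi_i'=\varrho'/2$. After integrating by parts, we arrive at
\eqref{in:lower} with
\[
r=-\frac12\partial_X^2(\gamma_X^{-2})-\partial_X\Big(\frac{\gamma_{XX}}{2\gamma_X^3}\Big)
-\frac{\gamma_{XX}^2}{4\gamma_X^4}.
\]
This proves Proposition~\ref{prop:key}. \qed

\section{Complements on the variational problem}\label{sec:duality}
Here we prove Proposition~\ref{prop:duality}. We pass from weights to densities, and then from
densities to displacements. The starting point is the identity
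\begin{equation}\label{id:Legendre}
\Pi(s)=\max_{\rho\geq0}\Big(s\rho-\frac{\pi^2}3\rho^3\Big),
\end{equation}
where the maximum is attained at $\rho=\Pi'(s)$. For $\rho,j\in L^1_{\rm loc}(\R^2)$ with
$\rho\geq0$, define
\[
\mathcal E(\rho,j)=\int_{\R^2}\Big[\frac{j^2}{4\rho}+\mathcal B(X,\rho)\Big],\qquad
\mathcal B(X,\rho)=\frac{\pi^2}3\rho^3-cX\rho+p(X).
\]
Where $\rho=0$, the quotient is $0$ if $j=0$ and $+\infty$ otherwise. By \eqref{id:Legendre},
$\mathcal B\geq0$. The functional $\mathcal E$ is convex and weakly lower semicontinuous in
$L^1_{\rm loc}$. By H\"older's inequality, a bound on $\mathcal E$ bounds $\rho$ in
$L^3_{\rm loc}$ and $j$ in $L^{3/2}_{\rm loc}$. We call $(\rho,j)$ \emph{admissible} if
$\mathcal E(\rho,j)<\infty$ and $\rho_Y+j_X=0$ in the sense of distributions. Its \emph{value}
is $\int V\rho-\mathcal E(\rho,j)$.

\begin{lemma}\label{lem:pair}\sl
There is an admissible pair whose value is at least $\inf\mathcal J$.
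\end{lemma}

\begin{proof}
Choose $\zeta_1,\zeta_2,\dots\in\D$ so that each test function is a $C^1$-limit of elements of
this sequence with supports in a common compact set. By the convexity of $\Pi$, we have
$\mathcal J\geq\int V\rho_0$. Hence $\mathcal J(f)+n^{-1}\|f\|_{L^2}^2$ has a minimizer $f_n$ in
the span of $\zeta_1,\dots,\zeta_n$. Comparison with $f=0$ gives $\|f_n\|_{L^2}^2\leq Cn$. Put
\[
\rho_n=\Pi'\big(cX+V+\partial_Yf_n+(\partial_Xf_n)^2\big),\qquad j_n=2\rho_n\partial_Xf_n.
\]
For $\zeta$ in that span, the Euler--Lagrange equation reads
\begin{equation}\label{id:EL}
\int_{\R^2}(\rho_n\zeta_Y+j_n\zeta_X)=-\frac2n\langle f_n,\zeta\rangle.
\end{equation}
By \eqref{id:Legendre}, and by \eqref{id:EL} with $\zeta=f_n$,
\[
\int V\rho_n-\mathcal E(\rho_n,j_n)
=\mathcal J(f_n)-\int(\rho_n\partial_Yf_n+j_n\partial_Xf_n)\geq\inf\mathcal J.
\]
Since $V\in\D$, we have $\int V\rho_n\leq\frac12\mathcal E(\rho_n,j_n)+C$. So
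$\mathcal E(\rho_n,j_n)$ is bounded, and a subsequence converges weakly in
$L^3_{\rm loc}\times L^{3/2}_{\rm loc}$. The limit satisfies the continuity equation by
\eqref{id:EL}, and its value is at least $\inf\mathcal J$ by semicontinuity.
\end{proof}

\begin{lemma}\label{lem:regular}\sl
For every $\delta>0$, there is an admissible pair with value at least $\inf\mathcal J-\delta$
that has the following properties.
\begin{enumerate}
\item[(a)] The density $\rho$ has a positive lower bound on each compact set.
\item[(b)] The function $e(Y)=\int_\R\mathcal B(X,\rho(X,Y))\,\dd X$ is bounded and tends to $0$
as $|Y|\to\infty$.
\item[(c)] The function $h(X,Y)=\int_{-\infty}^X\rho(X',Y)\,\dd X'$ and its derivative $h_Y$ are
continuous, and $h_Y=-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d$ is a displacement, the push-forward of $(\rho_0,\rho_0d_Y)$ under $X\mapsto X+d$ is
admissible. If moreover $d(0,Y)<-n$ for $|Y|\leq n$, its density is continuous and positive on
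$[-n,n]^2$. Take one such pair for each $n$, and form a convex combination with positive weights
that decrease fast enough. The result is admissible and satisfies (a). Mix a small proportion of
it with the pair of Lemma~\ref{lem:pair}, and convolve in $Y$ with a narrow non-negative
mollifier. By convexity, the value decreases by less than $\delta$, and (a) is preserved. By
Jensen's inequality, $e$ is at most the convolution of the mollifier with an integrable function.
This gives (b).

For $X<0$ we have $\mathcal B\geq c|X|\rho$. So, for any admissible pair, $\rho$ is integrable
on each set $(-\infty,X_0)\times(-Y_0,Y_0)$. The same holds for $j$, by the Cauchy--Schwarz
inequality. The distribution $h_Y+j$ is independent of $X$ and tends to zero as $X\to-\infty$, so
it vanishes. Before the convolution, $h$ is continuous and monotone in $X$ for almost every $Y$,
and locally integrable in $Y$. After it, $h$ and $h_Y$ are continuous by dominated convergence.
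\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:duality}]
Let $(\rho,j)$ be as in Lemma~\ref{lem:regular}.

\emph{Step 1: passing to Lagrangian variables.}
Since $e(Y)<\infty$, the function $\rho(\cdot,Y)$ is not integrable at $+\infty$. So $h(\cdot,Y)$
is an increasing bijection from $\R$ onto $(0,\infty)$. For $X>0$, define $\gamma=X+d(X,Y)$ by
\[
h(\gamma,Y)=\int_0^X\rho_0=\frac{p(X)}c.
\]
By (a) and (c), $\gamma$ is locally Lipschitz in $\{X>0\}$. For each $Y$, both $\gamma(\cdot,Y)$
and its inverse are locally absolutely continuous. Differentiating, we get almost everywhere
\[
\rho(\gamma,Y)\gamma_X=\rho_0,\qquad \rho(\gamma,Y)d_Y=j(\gamma,Y).
\]
In particular, $d_X>-1$ almost everywhere, and
\begin{equation}\label{id:change}
\int_{\R^2}V\rho=\int_{\{X>0\}}V(\gamma,Y)\rho_0,\qquad
\int_{\R^2}\frac{j^2}\rho=\int_{\{X>0\}}d_Y^2\rho_0.
\end{equation}

Let $\Lambda(X,s)=\int_0^s(p(X+s')-p(X))\,\dd s'$. This function is non-negative and convex in
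$s$. Using \eqref{id:p},
\begin{align*}
\mathcal B\big(\gamma,\rho(\gamma,Y)\big)\gamma_X
&=\tfrac12p\,\gamma_X^{-2}-\tfrac32p-p'd+p(\gamma)\gamma_X\\
&=\tfrac12p\,g(d_X)+\partial_X\big[\Lambda(X,d)\big].
\end{align*}
As $X\downarrow0$, we have $\gamma\to-\infty$ and
\[
p(X)|\gamma|=c|\gamma|\,h(\gamma,Y)\leq\int_{-\infty}^\gamma\mathcal B(X',\rho)\,\dd X'\to0.
\]
Hence $\Lambda(X,d)\to0$. Integrating from $0$ to $X$, we obtain
\begin{equation}\label{in:slice}
\frac12\int_0^Xp\,g(d_X)\,\dd X'+\Lambda\big(X,d(X,Y)\big)\leq e(Y)
\end{equation}
for all $X>0$ and $Y\in\R$. By \eqref{id:change} and \eqref{in:slice}, the three terms of
$\mathcal I(d)$ are finite and $\mathcal I(d)\geq\inf\mathcal J-\delta$.

Inequality \eqref{in:slice} also shows that
\begin{equation}\label{id:bounded}
\{(X,Y):X\geq X_0,\ |d(X,Y)|\geq\sigma\}\quad\text{is bounded for all }X_0,\sigma>0.
\end{equation}
Indeed, on this set $e(Y)\geq\min_\pm\Lambda(X,\pm\sigma)$. This minimum is continuous and
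positive for $X>0$, and it tends to infinity with $X$. So \eqref{id:bounded} follows from (b).

\emph{Step 2: approximation by displacements.}
We modify $d$ three times, and each modification lowers $\mathcal I$ by an arbitrarily small
amount. We call $d_Y^2\rho_0/4$ and $p\,g(d_X)/2$ the costs.

Let $k(X)=\int_\R d_Y(X,Y)^2\,\dd Y$. By \eqref{id:p} and \eqref{id:change}, $pk/X$ is integrable
on $(0,\infty)$. So there are arbitrarily small $X_0>0$ for which $p(X_0)k(X_0)$ is arbitrarily
small. Replace $d$ by $d(\max(X,X_0),Y)$. The integral of the first cost increases by at most
$p(X_0)k(X_0)/(4c)$, the second cost does not increase, and the term with $V$ changes by
$O(p(X_0))$. By \eqref{id:bounded}, the new function is bounded and tends to zero at infinity in
$\{X\geq0\}$.

Next, replace $d$ by $(1-\sigma)\sgn(d)(|d|-\sigma)_+$ with $\sigma>0$ small. At almost every
point, the gradient is either multiplied by $1-\sigma$ or replaced by zero. So the costs do not
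increase, while the term with $V$ changes by $O(\sigma)$. Now $d$ is Lipschitz, it has compact
support in $\{X\geq0\}$, and $d_X\geq-1+\sigma$.

Finally, extend $d$ to $X<0$ as $d(0,Y)$ times a cut-off in $X$ that varies so slowly that
$d_X\geq-1+\sigma$ still holds. Then mollify. We obtain displacements that converge uniformly to
$d$ and satisfy the same lower bound, and whose gradients converge boundedly almost everywhere.
So the values of $\mathcal I$ converge as well.

Thus the supremum of $\mathcal I$ over displacements is at least $\inf\mathcal J-\delta$, and
$\delta>0$ was arbitrary.
\end{proof}

\appendix
\section{Spectral kernels}\label{app:spectral}
For $w\in C_c^\infty(\R)$, let $(E_i^w,\varphi_i^w)$ be the eigenpairs of $L_R+w$, and write
\[
G(L_R+w)(X,X')=\sum_iG(E_i^w)\varphi_i^w(X)\varphi_i^w(X').
\]

\begin{lemma}\label{lem:spectral}\sl
Assume that $G:\R\to\R$ has finitely many discontinuities, and that
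$|G(E)|\leq C_0\big(e^{C_0E}+(1+|E|)^{-1}\big)$ for some $C_0>0$.
\begin{enumerate}
\item[(i)] For $\eps\leq1$, we have $\eps|G(L_R+w)(X,X')|\leq C$. The constant depends only on
$c$, $C_0$ and upper bounds for $|X|$, $|X'|$ and $\|w\|_{L^\infty}$.
\item[(ii)] If $\eps=1$ and $R\to\infty$, then
$G(L_R)(X,X')\to\int_\R G(cb)\phi_b(X)\phi_b(X')\,\dd b$.
\item[(iii)] If $\eps\to0$ and $R\to\infty$, then
\[
\eps\,G(L_R+w)(X,X)\to\frac1{2\pi}\int_\R G\big(cX+w(X)-\xi^2\big)\,\dd\xi.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the Brownian bridge from $X$ to $X'$ in time $\beta$, for the generator
$\eps^2\partial_X^2$. The Feynman--Kac formula reads
\begin{equation}\label{id:FK}
e^{\beta(L_R+w)}(X,X')=\frac{e^{-(X-X')^2/(4\beta\eps^2)}}{\eps\sqrt{4\pi\beta}}\,
\mathbb E\Big[\one_{\{\max|\omega|<R\}}\,e^{\int_0^\beta(c\omega+w(\omega))}\Big].
\end{equation}
The variable $\int_0^\beta\omega$ is Gaussian, with mean $\beta(X+X')/2$ and variance
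$\eps^2\beta^3/6$. Its moment generating function gives
\begin{equation}\label{id:mgf}
\mathbb E\,e^{c\int_0^\beta\omega}=e^{c\beta(X+X')/2+\eps^2c^2\beta^3/12}.
\end{equation}
Hence the measure $\nu=\eps\sum_i\varphi_i^w(X)^2\delta_{E_i^w}$ satisfies
\[
\int e^{\beta E}\,\dd\nu(E)\leq(4\pi\beta)^{-1/2}e^{C(\beta+\beta^3)}\qquad\text{for all }\beta>0.
\]
Taking $\beta=1/s$ gives $\nu([-s,\infty))\leq Cs^{1/2}$ for $s\geq1$, and taking $\beta=2C_0$
controls the right tail. So $\int|G|\,\dd\nu\leq C$, and $\int_{|E|>s}|G|\,\dd\nu\to0$ as
$s\to\infty$, uniformly in $\eps$ and $R$. With the Cauchy--Schwarz inequality, this proves (i).

In the setting of (iii), we can write $\omega=X+\eps\omega^0$ with a fixed bridge $\omega^0$. By
dominated convergence in \eqref{id:FK},
\[
\int e^{\beta E}\,\dd\nu\to\frac{e^{\beta(cX+w(X))}}{\sqrt{4\pi\beta}}
=\frac1{2\pi}\int_\R e^{\beta(cX+w(X)-\xi^2)}\,\dd\xi
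\]
for every $\beta>0$. Thus the moment generating functions of the finite measures $e^E\nu$
converge in a neighbourhood of the origin. By the continuity theorem \cite{Cu}, these measures
converge weakly. The limit has no atoms, so the tail bound above yields (iii).

For (ii), formulas \eqref{id:FK}, \eqref{id:mgf} and \eqref{id:Airy} give
$e^{\beta L_R}(X,X')\to H_\beta(X,X')$. Apply the same argument to the two positive measures
$\sum_i(\varphi_i(X)\pm\varphi_i(X'))^2\delta_{E_i}$, and subtract.
\end{proof}

\end{document}
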